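\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{The Gross--Witten transition in every dimension\\ and a massless phase for $U(n)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
In two dimensions, $U(n)$ lattice gauge theory reduces to a unitary matrix model that is governed by the discrete Painlev\'e II equation. For large $n$ this model has a phase transition at which a gap in the spectrum closes. Gross and Witten suggested in 1980 that the four-dimensional theory also has a transition between weak and strong coupling. We prove that there is one in every dimension. The spectrum of a plaquette fills the circle at strong coupling and has a gap at weak 't~Hooft coupling. The expected determinant of a plaquette is an order parameter, and for every $n$ it lies between two solutions of the discrete Painlev\'e II equation. Our main result is that in dimension four and higher a transition occurs already for finite $n$. At weak coupling the plaquette correlations are bounded from below by a power of the distance, so that there is no mass gap. This was known for $n=1$. Our proof covers all $n$, with a threshold for the 't~Hooft coupling that is uniform in $n$.
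\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the lattice gauge theory with gauge group $U(n)$ and the Wilson action. Let $d\ge2$ and let $L\geq 4$ be even. Every oriented edge $e$ of the torus $(\Z/L\Z)^d$ carries a matrix $U_e\in U(n)$, and the reversed edge carries $U_e^{-1}$. A plaquette $p$ is a unit square of the lattice, and $U_p$ is the ordered product of the four matrices around it. A change of base point or orientation replaces $U_p$ by a conjugate of $U_p^{\pm1}$. The model is the probability measure
\begin{equation}\label{eq:wilson}
\frac1Z\exp\Big(t\sum_p\Re\Tr U_p\Big)\prod_e dU_e,\qquad t=\tau n>0,
\end{equation}
where $dU_e$ is the Haar measure and each edge and plaquette is counted once. The parameter $\tau$ is the inverse 't~Hooft coupling. Small $\tau$ is called strong coupling and large $\tau$ weak coupling.

We will show that the two regimes are separated by a phase transition. This holds in the limit $n\to\infty$ for every $d$, and for each fixed $n$ if $d\ge4$. The precise statements are in Section~\ref{sec:state}. We first describe the solvable case $d=2$, which supplies the question and also one of the tools.

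\subsubsection*{The d-PII equation and the closing of a gap}

For $d=2$ and $L\to\infty$ the law of $U_p$ converges to
\begin{equation}\label{eq:GWW}
\frac1{D_0(t)}\,e^{t\Re\Tr U}dU,\qquad U\in U(n),
\end{equation}
where $D_0(t)$ is the normalizing constant. Gross and Witten \cite{GW} and Wadia \cite{Wadia} computed the limiting distribution of the eigenvalues $e^{i\theta_j}$ as $n\to\infty$. For $\tau\le1$ it has the density $(1+\tau\cos\theta)/2\pi$. For $\tau>1$ it is supported on the arc $|e^{i\theta}-1|\le2/\sqrt\tau$. A gap around $-1$ thus closes at $\tau=1$.

The transition can also be read off from
\begin{equation}\label{eq:an}
a_n(t)=\frac1{D_0(t)}\int_{U(n)}\det U\; e^{t\Re\Tr U}dU .
\end{equation}
Up to signs and a shift of the index, these numbers are the Verblunsky coefficients of the weight $e^{t\cos\theta}$. They solve the discrete Painlev\'e II equation (d-PII) \cite{PS},
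\[
a_{n+1}+a_{n-1}=\frac{2n}{t}\,\frac{a_n}{1-a_n^2},\qquad a_0=1,
\]
and it is well known that
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}a_n(\tau n)=\begin{cases}0,&\tau\le1,\\ \sqrt{1-1/\tau},&\tau>1.\end{cases}
\end{equation}
In a window around $\tau=1$ the two regimes are connected by the Hastings--McLeod solution of the Painlev\'e II equation \cite{BDJ}. Duits and Holcomb \cite{DH} studied this double scaling limit for the d-PII equation with boundary conditions, with a view to the closing of the gap in $\beta$-ensembles. Their paper was our starting point. We keep $\beta=2$ and ask what remains of the transition, and of the role of $a_n$, when $d>2$.

\subsubsection*{The question of Gross and Witten}

The two-dimensional model was solved as a guide to dimension four, and Gross and Witten suggested that a large $n$ transition between weak and strong coupling takes place there too. Green and Samuel \cite{GS} proposed the expected determinant as an order parameter for such transitions. Simulations support the existence of a transition, although not of the same order as for $d=2$. For $d=4$ they show a first order transition already for small $n$ \cite{CM}, and for $d=3$ we refer to \cite{BT}. The gap in the spectrum of $U_p$ at weak coupling is a working assumption in numerical studies of the large $n$ theory \cite{KNN}.

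\subsubsection*{Rigorous results in higher dimensions}

Strong coupling is well understood. For fixed $n$ and small $t$, correlations decay exponentially \cite{OS}, a property known as a mass gap. The large $n$ limit at small $\tau$ was solved by Chatterjee \cite{Ch1} for $SO(n)$. A mass gap in a range of $\tau$ that does not depend on $n$ was proved by Shen, Zhu and Zhu \cite{SZZ} for $SO(n)$ and $SU(n)$, and by Nissim \cite{Nissim} for $U(n)$.

Much less is known at weak coupling. For the abelian group $U(1)$ in dimension four, Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS} proved that there is a deconfined, massless phase. Their proofs rest on abelian duality. The group $U(n)$ contains a copy of $U(1)$, but for $n\geq2$ the Wilson action couples it to the non-abelian variables, and the effective abelian couplings are random and complex. For non-abelian groups, Borgs and Seiler \cite{BS} proved a deconfinement transition at positive temperature, where the lattice has a fixed finite extent in one direction. The leading term of the free energy as $t\to\infty$ was found in \cite{Ch2}. We are not aware of an earlier proof of a phase transition for \eqref{eq:wilson} on $\Z^d$ with $n\geq2$, or of a gap in the spectrum of $U_p$ at fixed $\tau$ for any $d\ge3$.

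\section{Statement of results}\label{sec:state}

We begin with the order parameter. It is real, because \eqref{eq:wilson} is invariant under complex conjugation. The d-PII equation turns out to control it in every dimension.

\begin{theorem}\label{thm:det}
For all $d\ge2$, $n\ge1$, $t>0$ and $L$ we have
\begin{equation}\label{eq:sandwich}
a_n(t)\le\E\det U_p\le a_n\big(2(d-1)t\big).
\end{equation}
In particular, if $t=\tau n$ and $L$ depends on $n$ in an arbitrary way, then
\[
\lim_{n\to\infty}\E\det U_p=0\quad\text{for }\tau\le\frac1{2(d-1)},\qquad
\liminf_{n\to\infty}\E\det U_p\ge\sqrt{1-1/\tau}\quad\text{for }\tau>1 .
\]
\end{theorem}

Hence no large $n$ limit of $\E\det U_p$ is an analytic function of $\tau\in(0,\infty)$, and the order parameter becomes positive no later than in two dimensions. The lower bound is attained for $d=2$ and $L\to\infty$. For $n=1$ it follows from Ginibre's inequality \cite{Gin}, which is not available for non-abelian gauge groups. The proof in Section~\ref{sec:det} replaces it by an inequality for minors of a Toeplitz matrix of Bessel functions.

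The next theorem says that a gap opens in the spectrum, as it does for $d=2$. Throughout, $\|\cdot\|$ is the operator norm.

\begin{theorem}\label{thm:gap}
Let $d\ge2$ and $t=\tau n$, and let $L$ depend on $n$ in an arbitrary way.
\begin{enumerate}
\item If $\tau\le\frac1{112(d-1)}$, then every limit point of the mean eigenvalue distribution of $U_p$, as $n\to\infty$, has a density that is at least $\frac7{16\pi}$ on the whole circle.
\item If $\tau\ge1.34$, then there are an arc around $-1$ and a constant $c>0$, both depending only on $\tau$, such that $U_p$ has an eigenvalue in this arc with probability at most $e^{-cn}$.
\item For all $\tau$ and $n$,
\[
\Prob\big(\|U_p-1\|\ge9/\sqrt\tau\big)\le e^{-n}.
\]
This remains true if $U(n)$ is replaced by any closed subgroup, such as $SU(n)$ or $SO(n)$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:gap}. The first part is included for contrast and follows from known strong coupling methods \cite{Ch1,CGM}. The other two parts are new, as far as we know. The difficulty is that a single eigenvalue changes the action by an amount of order $n$, whereas the free energy per site is of order $n^2$. We avoid estimating the free energy by using Gaussian domination \cite{FSS}, which was applied to gauge theories in \cite{BS}, with perturbations of rank one.

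For the main result we fix $n$ and let $L\to\infty$. An \emph{infinite volume state} is any subsequential weak limit of the measures \eqref{eq:wilson}. Such limits exist by compactness. The gauge invariant variables
\[
S_p=\Im\Tr U_p
\]
have mean zero, and we measure their correlations by
\[
\Gamma(R)=\max\big\{|\E\, S_pS_q| \;:\; \dist(p,q)=R\big\}.
\]
Here $\dist$ is the $\ell^\infty$ distance between subsets of $\mathbb R^d$.

\begin{theorem}\label{thm:main}
For every $d\ge4$ there is a constant $C_d$ with the following property. Let $n\geq 1$ and $\tau\ge80+C_d/n$. Then for every infinite volume state there is a $c>0$ such that
\[
\Gamma(R)\ge c\,R^{-2d}
\]
for all sufficiently large even $R$. In particular, the theory has no mass gap.
\end{theorem}

Since $\Gamma$ decays exponentially for small $\tau$ \cite{OS}, the $U(n)$ lattice gauge theory in dimension $d\geq4$ has a phase transition for every $n$. The value of $\tau$ at which the mass gap is lost is bounded above uniformly in $n$, and by \cite{Nissim} it is also bounded away from zero. It is therefore on the scale of the Gross--Witten transition.

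Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. The gap makes it possible to take a real logarithm of $\det U_p$. This gives a $2$-form that is closed except at rare defects, the analogues of the monopoles of \cite{DT}. For $d\geq4$ the defects can be removed by local corrections. The flux of the corrected form through a large loop can then be computed on any surface that spans the loop, and yet it responds to a change of the field far from the loop. This forces long range correlations. In spirit the argument is a Goldstone theorem for the photon. The principle that the absence of topological defects implies slow decay appears in Aizenman's work \cite{Aiz} on the plane rotor.

\begin{remark}
The proof of Theorem~\ref{thm:main} uses that the gauge group contains all scalar unitary matrices. It says nothing about $SU(n)$, for which a mass gap is expected at weak coupling when $d=4$. We also do not determine the order of the transition, we do not prove that the free energy is singular, and we do not show that the thresholds in the three theorems coincide. The numerical constants are not optimal, and the true decay of $\Gamma$ should be $R^{-d}$.
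\end{remark}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

\subsection{The transfer operator}\label{subsec:transfer}

In this subsection the gauge group is any closed subgroup $G$ of $U(n)$. We choose a coordinate direction and call it time. Let $E$ be the set of positively oriented edges in one time slice. A plaquette $p$ that contains the time direction joins an edge $e=(x,y)$ of one slice to its copy in the next. Let $u,u'\in G^E$ be the configurations on these two slices, and let $g_x$ be the matrix on the time-like edge above $x$. Then
\[
U_p=X_pY_p^*,\qquad X_p=u_e,\qquad Y_p=g_xu'_eg_y^*,
\]
and $\Re\Tr U_p=n-\frac12\|X_p-Y_p\|_2^2$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

We use three operators on $L^2(G^E)$. The first is the multiplication $M$ by the weight of the plaquettes inside the slice. The second is the orthogonal projection $\Pi$ that averages over the gauge transformations $u_e\mapsto g_xu_eg_y^*$. These commute, so that $B=\Pi M\ge0$. The third is the operator $K$ with kernel
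\[
K(u,u')=\exp\Big(-\frac t2\sum_{e\in E}\|u_e-u'_e\|_2^2\Big).
\]
Integration over the time-like edges produces $\Pi$, and hence
\begin{equation}\label{eq:Z}
Z=e^{tnL|E|}\Tr\,(KB)^L .
\end{equation}
The following lemma is a form of Gaussian domination. Its proof is that of \cite{FSS}.

\begin{lemma}\label{lem:domination}
Let $\mathcal Q$ be a set of plaquettes that contain the time direction. For $p\in\mathcal Q$ let $J_p$ be an affine isometry of $(\mathbb C^{n\times n},\|\cdot\|_2)$. Then
\[
\E\exp\Big(\frac t2\sum_{p\in\mathcal Q}\big(\|X_p-Y_p\|_2^2-\|J_pX_p-Y_p\|_2^2\big)\Big)\le1 .
\]
\end{lemma}

\begin{proof}
Let $V$ be the Euclidean space $(\mathbb C^{n\times n})^E$. For $u\in V$ let $f_u\in L^2(V)$ be the normalized positive multiple of $z\mapsto e^{-t|z-u|^2}$. Then $\langle f_u,f_{u'}\rangle=e^{-t|u-u'|^2/2}$. So $K=A^*A$, where $A:L^2(G^E)\to L^2(V)$ is the Hilbert--Schmidt operator $Ah=\int h(u)f_u\,du$.

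If $J$ is an isometry of $V$, then $f_{Ju}=f_u\circ J^{-1}$. The kernel $K(Ju,u')$ therefore belongs to an operator $A^*WA$ with $W$ unitary. With the positive trace class operator $T=ABA^*$, the expectation in the lemma equals
\[
\frac{\Tr(W_1T\,W_2T\cdots W_LT)}{\Tr T^L}
\]
for certain unitary operators $W_1,\dots,W_L$. This is at most $1$ by H\"older's inequality for the Schatten norms.
\end{proof}

\begin{lemma}\label{lem:tail}
With $\mathcal Q$ as in Lemma~\ref{lem:domination} and $\sigma>0$,
\[
\Prob\big(\|U_p-1\|\ge\sigma\text{ for all }p\in\mathcal Q\big)\le\exp\Big(-|\mathcal Q|\Big(\frac{t\sigma^2}8-9n\Big)\Big).
\]
\end{lemma}

\begin{proof}
Fix unit vectors $v_p,w_p\in\mathbb C^n$ and take $J_pX=X-\frac\sigma2v_pw_p^*$. Lemma~\ref{lem:domination} gives
\[
\E\exp\Big(\frac{t\sigma}2\sum_{p\in\mathcal Q}\Re v_p^*(X_p-Y_p)w_p\Big)\le e^{|\mathcal Q|t\sigma^2/8}.
\]
So the probability that $\Re v_p^*(X_p-Y_p)w_p\ge\sigma/2$ for all $p\in\mathcal Q$ is at most $e^{-|\mathcal Q|t\sigma^2/8}$. The unit sphere of $\mathbb C^n$ has a $\frac14$-net $\mathcal N$ with at most $9^{2n}$ points, and
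\[
\|U_p-1\|=\|X_p-Y_p\|\le2\max_{v,w\in\mathcal N}\Re v^*(X_p-Y_p)w .
\]
The claim follows from a union bound, since $9^4<e^9$.
\end{proof}

\subsection{Weak coupling}

\begin{proof}[Proof of parts 2 and 3]
Part 3 is Lemma~\ref{lem:tail} with $\mathcal Q=\{p\}$ and $\sigma=9/\sqrt\tau$.

For part 2 let $v$ be a unit vector and take $J_pX=(1-2vv^*)X$ in Lemma~\ref{lem:domination}. This gives
\[
\E\exp(-2t\Re v^*U_pv)\le1 .
\]
We average over $v$ on the unit sphere. Let $\Omega_s$ be the event that $U_p$ has an eigenvalue $e^{i\theta}$ with $\sin^2(\theta/2)\ge s$, and let $w$ be a corresponding unit eigenvector. On $\Omega_s$ we have $\Re v^*U_pv\le1-2s|v^*w|^2$. The set of $v$ with $|v^*w|^2\ge1-\rho$ has measure $\rho^{n-1}\ge\rho^n$. With $\rho=1/(4\tau)$ we obtain
\[
\Prob(\Omega_s)\le e^{-nc(s)},\qquad c(s)=s(4\tau-1)-2\tau-\log(4\tau).
\]
For $\tau\ge1.34$ we have $c(1)=2\tau-1-\log(4\tau)>0$, and so $c(s)>0$ for some $s<1$.
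\end{proof}

\subsection{Strong coupling}

Let $e$ be an edge of $p$ and condition on all other edges. Then $U_p=UV$ with $U=U_e$ and $V$ a fixed unitary matrix. Since $e$ lies in $2(d-1)$ plaquettes, the law of $U$ is proportional to
\begin{equation}\label{eq:onelink}
e^{t\Re\Tr UH}dU,\qquad\text{where }\|H\|\le2(d-1).
\end{equation}

\begin{proof}[Proof of part 1]
Put $\tr=n^{-1}\Tr$ and $\kappa=(d-1)\tau\le\frac1{112}$. A word of degree $k$ is a product $F=UV_1\cdots UV_k$ with fixed matrices $V_i$ of norm at most $1$. Define
\[
\mu(k_1,\dots,k_r)=\limsup_{n\to\infty}\ \sup\Big|\E\prod_{i=1}^r\tr F_i\Big|\le1,
\]
where the supremum is over all measures \eqref{eq:onelink} and all words $F_i$ of degree $k_i$. Entries $k_i=0$ are omitted, and $\mu=1$ for the empty sequence.

Let $F$ be a word of degree $k\ge1$, and write $F=F'_lF''_l$ where $F'_l=UV_1\cdots UV_l$. Let $\Phi$ be a product of normalized traces of words with degrees $\mathbf k$. We integrate $F_{ij}\Phi$ by parts along $U\mapsto e^{sE_{ij}}U$, with $E_{ij}$ the matrix units, and sum over $i,j$. This gives the loop equation
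\[
\E\Big[\Big(\tr F+\sum_{l=1}^{k-1}\tr F'_l\,\tr F''_l\Big)\Phi\Big]=\frac\tau2\,\E\big[\big(\tr (FH^*U^*)-\tr (FUH)\big)\Phi\big]+O(n^{-2}).
\]
Hence
\begin{equation}\label{eq:loop}
\mu(k,\mathbf k)\le\sum_{l=1}^{k-1}\mu(l,k-l,\mathbf k)+\kappa\,\mu(k-1,\mathbf k)+\kappa\,\mu(k+1,\mathbf k).
\end{equation}

Let $\mu_A(k_1,\dots,k_r)=\prod_iA^{k_i}/(28k_i^2)$. If we insert $\mu_A$ in the right-hand side of \eqref{eq:loop}, the result is at most
\[
\Big(\frac{4\zeta(2)}{28}+\frac{28\kappa}A+\kappa A\Big)\mu_A(k,\mathbf k)\le\frac34\,\mu_A(k,\mathbf k),\qquad 1\le A\le28 .
\]
Since $\mu\le1\le\mu_{28}$, induction on $j$ gives $\mu\le\mu_1+(3/4)^j\mu_{28}$ for all $j\geq0$. Thus $\mu(k)\le1/(28k^2)$, and this bounds the $k$-th Fourier coefficient of any limit point of the mean eigenvalue distribution. The claim follows since $2\zeta(2)/28<1/8$.
\end{proof}

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

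The statements for $n\to\infty$ follow from \eqref{eq:sandwich} and \eqref{eq:limit}. A short proof of \eqref{eq:limit} is included in Section~\ref{subsec:limit}. We prove the two bounds in \eqref{eq:sandwich} separately.

\subsection{The lower bound}

The irreducible characters $\chi_\lambda$ of $U(n)$ are indexed by $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\Z^n$. For $k\in\Z$ we write $\lambda+k=(\lambda_i+k)_i$, so that $\chi_{\lambda+k}=(\det)^k\chi_\lambda$. We also put $|\lambda|=\sum\lambda_i$ and $\ell(\lambda)=\sum|\lambda_i|$. Define
\begin{equation}\label{eq:Dlambda}
D_\lambda(t)=\int_{U(n)}\chi_\lambda(U)e^{t\Re\Tr U}dU=\sum_{j\ge0}N_j(\lambda)\frac{(t/2)^j}{j!}.
\end{equation}
By the Pieri rule, $N_j(\lambda)$ counts the walks of length $j$ from $\lambda$ to $0$ that change one entry by $\pm1$ at each step and keep the entries ordered. It is positive precisely for $j=\ell(\lambda),\ell(\lambda)+2,\dots$. In particular $D_\lambda(t)>0$.

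\begin{proposition}\label{prop:key}
For all $\lambda$ and all $t>0$,
\[
D_{\lambda+1}(t)\,D_{\lambda-1}(t)\ge a_n(t)^2\,D_\lambda(t)^2 .
\]
\end{proposition}

Equality holds for $\lambda=0$. The proposition is proved in Section~\ref{sec:key}.

\begin{proof}[Proof of the lower bound]
We use the notation of Section~\ref{subsec:transfer}, with $p$ a time-like plaquette above the edge $e$. Let $\widetilde K$ be the operator with kernel $\Re\det(u_eu_e'^{\,*})K(u,u')$, and put
\[
Q=B(KB)^{L-1}=B^{1/2}\big(B^{1/2}KB^{1/2}\big)^{L-1}B^{1/2}\ge0 .
\]
As in \eqref{eq:Z} we have $\E\det U_p=\Tr(\widetilde KQ)/\Tr(KQ)$.

The operators $K$ and $\widetilde K$ are tensor products of convolutions with class functions, and they differ only in the factor at $e$. By the Peter--Weyl theorem there are orthogonal projections $\Pi_\lambda$ in the variable $u_e$, with sum $1$, such that the convolution with a class function $f$ acts on the range of $\Pi_\lambda$ as the scalar $\chi_\lambda(1)^{-1}\int f\chi_\lambda$. Therefore $\Pi_\lambda K\geq0$ and
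\[
\widetilde K=\sum_\lambda\frac{D_{\lambda+1}+D_{\lambda-1}}{2D_\lambda}\,\Pi_\lambda K .
\]
By the inequality of arithmetic and geometric means and Proposition~\ref{prop:key}, every coefficient is at least $a_n(t)$. So $\widetilde K\ge a_n(t)K$, and the bound follows because $Q\ge0$.
\end{proof}

\subsection{The upper bound}

For $x\in[0,\infty)^n$ and $\nu=0,1$ set
\[
Z_\nu(x)=\int_{U(n)}(\det U)^\nu\exp\Big(\sum_jx_j\Re U_{jj}\Big)dU,\qquad m_n(x)=\frac{Z_1(x)}{Z_0(x)} .
\]
We use the known formula \cite{BRT,SW}
\begin{equation}\label{eq:bessel}
Z_\nu(x)=c_n\,\frac{\det\big(x_j^{i-1}I_{\nu+i-1}(x_j)\big)_{i,j=1}^n}{\prod_{i<j}(x_j^2-x_i^2)},
\end{equation}
in which $I_\nu$ is the modified Bessel function and $c_n>0$ does not depend on $\nu$. By expanding the exponential in the integral one also finds
\begin{equation}\label{eq:small}
m_n(sx)=\frac{s^n\,x_1\cdots x_n}{2^n\,n!}+O(s^{n+1}),\qquad s\to0 .
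\end{equation}

\begin{lemma}\label{lem:monotone}
The function $m_n$ is positive and non-decreasing in each variable on $(0,\infty)^n$.
\end{lemma}

\begin{proof}
We use induction on $n$, with $m_0=1$, and may assume that the $x_j$ are distinct. The function $(xs)^kI_{\nu+k}(xs)$ is obtained from $I_\nu(xs)$ by applying a monic polynomial of degree $k$ in $s\partial_s$. So \eqref{eq:bessel} gives a ratio of Wronskians with respect to $s$,
\[
m_n(sx)=\frac{\Wr\big(I_1(x_1s),\dots,I_1(x_ns)\big)}{\Wr\big(I_0(x_1s),\dots,I_0(x_ns)\big)} .
\]

We compute it by Darboux transformations. Consider a system
\[
u'=\xi v+\alpha u,\qquad v'=\xi u+\beta v,
\]
where $\alpha,\beta$ are functions of $s$ that do not depend on the parameter $\xi$. The ratio $\rho=v/u$ satisfies
\begin{equation}\label{eq:riccati}
\rho'=\xi(1-\rho^2)-q\rho,\qquad q=\alpha-\beta .
\end{equation}
Let $(u_1,v_1)$ be a solution for $\xi=x_1$ without zeros, with ratio $\rho_1$. Put
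\[
\tilde u=u'-\frac{u_1'}{u_1}u=\xi v-x_1\rho_1u,\qquad \tilde v=v'-\frac{v_1'}{v_1}v=\xi u-\frac{x_1}{\rho_1}v .
\]
Differentiation shows that $(\tilde u,\tilde v)$ solves a system of the same form, with $\tilde\alpha=\beta+x_1(\rho_1^{-1}-\rho_1)$ and $\tilde\beta=\alpha-x_1(\rho_1^{-1}-\rho_1)$. By \eqref{eq:riccati}, $\tilde q=q+2\rho_1'/\rho_1$.

We start from $(u,v)=(I_0(\xi s),I_1(\xi s))$, for which $q=1/s$, and apply this step with $x_1,\dots,x_{n-1}$ in turn. After $k$ steps a function $f$ has been replaced by $\Wr(f_1,\dots,f_k,f)/\Wr(f_1,\dots,f_k)$, and the Wronskians of order less than $n$ have no zeros by the induction hypothesis. We conclude that
\[
\rho(s)=\frac{m_n(sx_1,\dots,sx_{n-1},s\xi)}{m_{n-1}(sx_1,\dots,sx_{n-1})}
\]
solves \eqref{eq:riccati} with $q=1/s+2\partial_s\log m_{n-1}(sx_1,\dots,sx_{n-1})$. Again by the induction hypothesis, $q>0$.

By \eqref{eq:small}, $\rho\sim\xi s/(2n)$ as $s\to0$. Since $\rho'>0$ where $\rho=0$ and $\rho'<0$ where $\rho=1$, we have $0<\rho<1$ for all $s>0$. In this range the right-hand side of \eqref{eq:riccati} is strictly increasing in $\xi$. The solutions for two values of $\xi$ are ordered near $s=0$, and therefore they stay ordered. As $m_n$ is symmetric and continuous, this proves the lemma.
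\end{proof}

\begin{proof}[Proof of the upper bound]
Condition as in \eqref{eq:onelink}. By the singular value decomposition, the conditional expectation of $\det U_p$ has absolute value $m_n(x)$, where the $x_j\le2(d-1)t$ are the singular values of $tH$. Now apply Lemma~\ref{lem:monotone} and $m_n(s,\dots,s)=a_n(s)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We fix $d\ge4$, $n\geq1$, $t\ge80n+C_d$ and an infinite volume state. The proof has three steps. We construct a closed real $2$-form $\psi$ with $e^{i\psi_p}=\det U_p$. We bound its correlations with $S_q$ in terms of $\Gamma$. Finally we show that a certain sum of these correlations, all at distance of order $R$, does not tend to zero.

A $k$-form is a function on the oriented $k$-cells of $\Z^d$ that changes sign with the orientation. We write $\dd$ for the coboundary operator and $\psi(\Sigma)$ for the sum of $\psi$ over an oriented surface $\Sigma$. Unless stated otherwise, the constants $C,c>0$ may depend on $d$, $n$ and $t$.

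\subsection{Bad plaquettes}

Call $p$ \emph{bad} if $\|U_p-1\|>19/20$, and \emph{good} otherwise. In any finite set $\mathcal Q$ of plaquettes, at least $2|\mathcal Q|/d$ contain a common direction. For $\sigma=19/20$ we have $t\sigma^2/8-9n\geq C_d/9$. So Lemma~\ref{lem:tail} gives
\[
\Prob(\text{all }p\in\mathcal Q\text{ are bad})\le\delta^{|\mathcal Q|},\qquad\delta=e^{-2C_d/(9d)} .
\]
The event is open, so that the bound passes to the infinite volume state.

Two plaquettes are adjacent if their distance is at most $1$. A \emph{cluster} is a connected component of the set of bad plaquettes. Let $r_p$ be the supremum of the sizes of the finite connected sets $\mathcal K$ of bad plaquettes with $\dist(\mathcal K,p)\le4|\mathcal K|$, and $r_p=0$ if there are none. The number of candidates for $\mathcal K$ of size $j$ is at most $C^j$, with $C$ depending only on $d$. We can therefore fix $C_d$ so large that
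\begin{equation}\label{eq:peierls}
\Prob(r_p\ge k)\le e^{-k},\qquad k\ge1 .
\end{equation}
In particular, all clusters are finite almost surely.

\subsection{A closed form}

For a positively oriented plaquette $p$ let $\phi_p$ be the sum of the arguments of the eigenvalues of $U_p$, each taken in $(-\pi,\pi]$. This defines a $2$-form with $e^{i\phi_p}=\prod_{e\in\partial p}\det U_e$. Hence
\[
m=\frac1{2\pi}\,\dd\phi
\]
is a closed $3$-form with integer values, and $|m|\le3n$.

\begin{lemma}\label{lem:cube}
If $\|U_p-1\|<1$ for all six faces of a $3$-cell, then $m$ vanishes on that cell.
\end{lemma}

\begin{proof}
By the lattice Bianchi identity there are conjugates $W_1,\dots,W_6$ of the matrices of the outward oriented faces with $W_1\cdots W_6=1$. Write $W_j=e^{iH_j}$ with $H_j$ Hermitian and $\|H_j\|<\pi/3$. We have to show that $\sum_j\Tr H_j=0$.

As $s$ runs over $[0,1]$, the matrix $W(s)=e^{isH_1}e^{isH_2}e^{isH_3}$ moves every unit vector along a curve of length less than $\pi$ on the sphere. So $-1$ is never an eigenvalue of $W(s)$, and the principal value $\Tr\log W(s)$ is continuous in $s$. It agrees with $is\Tr(H_1+H_2+H_3)$ modulo $2\pi i$, and hence exactly. The same holds for $W_4W_5W_6$. This is the inverse of $W_1W_2W_3$, so the two traces cancel.
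\end{proof}

The next lemma is standard, see for instance \cite{FS}. It is the only step that fails for $d=3$.

\begin{lemma}\label{lem:fill}
Let $\mu$ be a closed integer $3$-form with finite support. Then $\mu=\dd\eta$ for an integer $2$-form $\eta$ with $|\eta|\le d\,\|\mu\|_{\ell^1}$ that is supported within distance $1$ of the smallest box containing the support of $\mu$.
\end{lemma}

\begin{proof}
On the dual lattice $\mu$ is a cycle of dimension $d-3\ge1$. Project it in the first coordinate onto a face of its bounding box. The projection is a cycle whose $\ell^1$ norm is no larger. The difference is the boundary of the chain that is swept out, and the coefficients of that chain are at most $\|\mu\|_{\ell^1}$. After we have done this for all $d$ coordinates, the cycle is supported on a point. It then vanishes, because its dimension is positive.
\end{proof}

For every $\mu$ we fix one such form $\eta[\mu]$. Two $3$-cells are adjacent if they are faces of a common $4$-cell. The restrictions of $m$ to the connected components of its support are closed, and we call them the components of $m$. By Lemma~\ref{lem:cube}, each component is attached to a unique cluster, in the sense that all its cells have a face in that cluster. Define
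\begin{equation}\label{eq:psi}
\psi=\phi-2\pi\sum_\mu\eta[\mu],
\end{equation}
where $\mu$ runs over the components of $m$.

A cluster $\mathcal K$ has diameter less than $2|\mathcal K|$. If $\mu$ is attached to $\mathcal K$, then $\eta[\mu]$ is therefore supported within distance $4|\mathcal K|$ of every point of $\mathcal K$. Consequently all components that contribute to $\psi_p$ lie within distance $7r_p$ of $p$. So the sum in \eqref{eq:psi} is almost surely locally finite, and
\begin{equation}\label{eq:psibound}
\dd\psi=0,\qquad|\psi_p|\le C(1+r_p)^d .
\end{equation}

\begin{lemma}\label{lem:RP}
Let $R\geq12$ be even and $\dist(p,q)\ge R-1$. Then
\[
|\E\,\psi_pS_q|\le C\sqrt{\Gamma(R)}+Ce^{-cR}.
\]
\end{lemma}

\begin{proof}
Let $\psi'_p$ be defined as in \eqref{eq:psi}, but with only those components that lie within distance $R/4$ of $p$. It depends only on the edges within distance $R/4+2$ of $p$. It satisfies the bound in \eqref{eq:psibound}, and it equals $\psi_p$ unless $7r_p>R/4$. By \eqref{eq:peierls},
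\[
\E(\psi'_p)^2\le C,\qquad\E|\psi_p-\psi'_p|\le Ce^{-cR}.
\]

There is a lattice hyperplane at distance $R/2$ from $q$ that separates $q$ from these edges. Let $\vartheta$ be the reflection in it. The measures \eqref{eq:wilson} are invariant and positive under reflections in lattice hyperplanes. Indeed, given the edges in two opposite hyperplanes, the two halves of the torus are independent and their laws are mirror images. The infinite volume state inherits both properties. The Cauchy--Schwarz inequality for the form $(f,g)\mapsto\E[f\cdot(g\circ\vartheta)]$ gives
\[
\big(\E\,\psi'_pS_q\big)^2\le\E\big[\psi'_p\,(\psi'_p\circ\vartheta)\big]\;\E\big[S_q\,(S_q\circ\vartheta)\big]\le C\,\Gamma(R),
\]
since $S_q\circ\vartheta=\pm S_{\vartheta q}$ and $\dist(q,\vartheta q)=R$.
\end{proof}

\subsection{A sum rule}

Let $\gamma$ be the positively oriented boundary of the square $[-R,R]^2\times\{0\}^{d-2}$. It cuts the boundary of the three-dimensional box $[-R,R]^2\times[-2R,2R]\times\{0\}^{d-3}$ into two surfaces $\Sigma_\pm\subset\{\pm x_3\ge0\}$. We orient them so that $\partial\Sigma_\pm=\gamma$. Every closed $2$-form has the same sum over both. In particular we can set
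\[
F=\psi(\Sigma_+)=\psi(\Sigma_-).
\]
By \eqref{eq:peierls} and \eqref{eq:psibound} we have $\E F^2\le CR^4$.

Let $\omega$ be the $1$-form that equals $1$ on the edges from $x$ to $x+e_2$ with
\[
1\le x_1\le2R,\qquad x_2=0,\qquad|x_j|\le R\quad(j\ge3),
\]
and vanishes on all other positively oriented edges. Exactly one of these edges lies on $\gamma$, and so
\[
\dd\omega(\Sigma_\pm)=\omega(\gamma)=1 .
\]
Let $\mathcal T$ be the support of $\dd\omega$. It consists of $O(R^{d-2})$ plaquettes, on which $\dd\omega=\pm1$. All points of $\mathcal T$ have $x_2\in[0,1]$, and they satisfy $x_1\in[0,1]$, or $x_1\ge2R$, or $|x_j|\ge R$ for some $j\ge3$. Hence $\dist(\mathcal T,\gamma)\ge R-1$. Every plaquette lies in one of the half-spaces $\{\pm x_3\geq0\}$, and it follows that
\begin{equation}\label{eq:far}
\text{each $q\in\mathcal T$ has distance at least $R-1$ from $\Sigma_+$ or from $\Sigma_-$.}
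\end{equation}

\begin{proposition}\label{prop:sumrule}
As $R\to\infty$,
\[
t\sum_{q\in\mathcal T}(\dd\omega)_q\,\E\,FS_q\longrightarrow n .
\]
\end{proposition}

\begin{proof}
Put $\varepsilon=R^{-3d}$ and $U_e^\varepsilon=e^{i\varepsilon\omega_e}U_e$, so that $U^\varepsilon_q=e^{i\varepsilon(\dd\omega)_q}U_q$. A superscript $\varepsilon$ marks the quantities that are computed from $U^\varepsilon$. We evaluate $\E(F^\varepsilon-F)$ in two ways.

By the invariance of the Haar measure, the law of $U^\varepsilon$ has the density
\[
\exp\Big(t\sum_{q\in\mathcal T}\Re\big[(e^{-i\varepsilon(\dd\omega)_q}-1)\Tr U_q\big]\Big)=1+\varepsilon t\sum_{q\in\mathcal T}(\dd\omega)_qS_q+O(\varepsilon^2R^{2d-4})
\]
with respect to the law of $U$. This holds on large tori, and hence in the limit. Therefore $\E(F^\varepsilon)^2\le CR^4$ and
\begin{equation}\label{eq:first}
\frac{\E(F^\varepsilon-F)}\varepsilon=t\sum_{q\in\mathcal T}(\dd\omega)_q\,\E\,FS_q+o(1).
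\end{equation}

Next let $\Omega$ be the event that $r_q<R/10$ for all $q\in\mathcal T$. We claim that
\begin{equation}\label{eq:second}
F^\varepsilon-F=n\varepsilon\qquad\text{on }\Omega .
\end{equation}
In what follows, bad plaquettes and clusters refer to $U$. A good plaquette still satisfies $\|U_p^\varepsilon-1\|<1$. Thus
\[
\phi^\varepsilon=\phi+n\varepsilon\,\dd\omega+2\pi j,\qquad m^\varepsilon=m+\dd j,
\]
where $j$ is an integer $2$-form supported on the bad plaquettes in $\mathcal T$. By Lemma~\ref{lem:cube}, the components of $m^\varepsilon$ are also attached to the clusters of $U$.

For a cluster $\mathcal K$ let $j_{\mathcal K}$ be the restriction of $j$ to $\mathcal K$. Let $\eta_{\mathcal K}$ and $\eta^\varepsilon_{\mathcal K}$ be the sums of $\eta[\mu]$ over the components of $m$ and of $m^\varepsilon$ that are attached to $\mathcal K$. No $3$-cell has faces in two different clusters, so $\dd\eta^\varepsilon_{\mathcal K}-\dd\eta_{\mathcal K}=\dd j_{\mathcal K}$. The form $z_{\mathcal K}=j_{\mathcal K}-\eta^\varepsilon_{\mathcal K}+\eta_{\mathcal K}$ is therefore closed, and
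\[
\psi^\varepsilon-\psi=n\varepsilon\,\dd\omega+2\pi\sum_{\mathcal K}z_{\mathcal K}.
\]
If $\mathcal K$ contains no plaquette of $\mathcal T$, then $j_{\mathcal K}=0$, the attached components do not change, and $z_{\mathcal K}=0$. If $\mathcal K$ contains some $q\in\mathcal T$, then on $\Omega$ the form $z_{\mathcal K}$ is supported within distance $2R/5$ of $q$. By \eqref{eq:far} it vanishes on one of the two surfaces. Since it is closed, its sum over the other one is zero as well. This proves \eqref{eq:second}.

By \eqref{eq:peierls}, the complement of $\Omega$ has probability at most $Ce^{-cR}$. Together with the bounds on the second moments, \eqref{eq:second} shows that the left-hand side of \eqref{eq:first} is $n+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $q\in\mathcal T$ we compute $F$ on the surface given by \eqref{eq:far}. That surface has $O(R^2)$ plaquettes, and Lemma~\ref{lem:RP} applies to all of them. Since $\mathcal T$ has $O(R^{d-2})$ elements, Proposition~\ref{prop:sumrule} yields
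\[
\frac n{2t}\le CR^d\Big(\sqrt{\Gamma(R)}+e^{-cR}\Big)
\]
for large even $R$. This is the desired bound.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

The functions $D_{\lambda+k}$, $k\in\Z$, solve a Toda equation of elliptic type. We first prove a gradient estimate for this equation by a maximum principle, in the spirit of Modica's estimate \cite{Modica}. It gives a differential inequality in $t$, which for $\lambda=0$ is the Painlev\'e equation satisfied by $a_n$. A comparison argument then finishes the proof.

\subsection{The Toda equation}

We fix $\lambda$, and a dot denotes the derivative $t\,\partial_t$. For $k\in\Z$ put
\[
y_k=1-\frac{D_{\lambda+k+1}D_{\lambda+k-1}}{D_{\lambda+k}^2},\qquad v_k=t\,\partial_t\log\frac{D_{\lambda+k+1}}{D_{\lambda+k}} .
\]

\begin{lemma}\label{lem:toda}
We have $(t\partial_t)^2\log D_{\lambda+k}=t^2y_k$ and $0<y_k<1$. Consequently
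\begin{equation}\label{eq:toda}
\dot v_k=t^2(y_{k+1}-y_k),\qquad\dot y_k=-(1-y_k)(v_k-v_{k-1}).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to take $k=0$. Let $\Delta=\int\chi_\lambda(U)\exp(t_+\Tr U+t_-\Tr U^{-1})\,dU$. By Weyl's formulas,
\[
\Delta=\det\big(f_{\lambda_i-i+j}\big)_{i,j=1}^n,\qquad f_l=\oint z^le^{t_+z+t_-/z}\frac{dz}{2\pi iz},
\]
and the derivatives with respect to $t_\pm$ are $\partial_\pm f_l=f_{l\pm1}$. For $n\ge2$ let $[a,b]$ be the determinant with the columns $j=a,2,\dots,n-1,b$. Then
\[
\Delta=[1,n],\quad\partial_+\Delta=[1,n+1],\quad\partial_-\Delta=[0,n],\quad\partial_+\partial_-\Delta=\Delta+[0,n+1].
\]
At $t_\pm=t/2$ we also have $[0,1][n,n+1]=D_{\lambda-1}D_{\lambda+1}$. The Pl\"ucker relation
\[
[0,1][n,n+1]-[0,n][1,n+1]+[0,n+1][1,n]=0
\]
now gives
\begin{equation}\label{eq:cov}
\partial_+\partial_-\log\Delta\,\big|_{t_\pm=t/2}=y_0 .
\end{equation}
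For $n=1$ this is immediate.

Since $\chi_\lambda$ is homogeneous, $\Delta=(t_-/t_+)^{|\lambda|/2}D_\lambda(2\sqrt{t_+t_-})$. So the left-hand side of \eqref{eq:cov} equals $t^{-2}(t\partial_t)^2\log D_\lambda$. Finally, $(t\partial_t)^2\log D_\lambda$ is the variance of $j$ with respect to the weights in the series \eqref{eq:Dlambda}. Hence $y_0>0$, and $y_0<1$ is clear.
\end{proof}

\begin{lemma}\label{lem:asymp}
Let $r=\sqrt{t^2+k^2}$. As $r\to\infty$ with $k\in\Z$ and $t>0$,
\[
y_k=\frac{n+o(1)}r,\qquad v_k=\frac{nk}r+o(1).
\]
\end{lemma}

\begin{proof}
In the integral over the eigenvalues for $D_{\lambda+k}$ we move all contours to the circle of radius $(r-k)/t$. The integrand becomes a constant multiple of
\[
\chi_\lambda(e^{i\theta})\prod_{j=1}^ne^{r(\cos\theta_j-1)+ik(\theta_j-\sin\theta_j)}\prod_{j<l}|e^{i\theta_j}-e^{i\theta_l}|^2,\qquad\theta\in[-\pi,\pi]^n .
\]
Let $\langle\cdot\rangle$ be the normalized integral with this complex weight. We have $|k|\le r$ and $\chi_\lambda(1)>0$. By dominated convergence, the moments of the $\sqrt r\,\theta_j$ tend to those of the eigenvalues of the Gaussian unitary ensemble with weight $e^{-\Tr X^2/2}$, and the absolute moments stay bounded. For that ensemble $\E(\Tr X)^2=n$ and $\E\Tr X^2=n^2$.

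By \eqref{eq:cov}, $y_k$ is the covariance of $\sum e^{i\theta_j}$ and $\sum e^{-i\theta_j}$. This gives the first formula. Similarly $h=\langle\sum(1-\cos\theta_j)\rangle=(n^2+o(1))/(2r)$. A common rotation of all $\theta_j$ shows that $r\langle\sum\sin\theta_j\rangle=i(|\lambda|+kh)$. Hence
\[
t\,\partial_t\log D_{\lambda+k}=\Big\langle\sum_j(r\cos\theta_j-ik\sin\theta_j)\Big\rangle=nr+\frac{|\lambda|k}r-\frac{n^2t^2}{2r^2}+o(1).
\]
The second formula follows by taking the difference in $k$.
\end{proof}

\subsection{A maximum principle}

\begin{lemma}\label{lem:P}
The function $P_k=t^2y_ky_{k+1}+v_k^2$ satisfies $P_k\le n^2$ for all $k\in\Z$ and $t>0$. If $\lambda=0$, then $P_k=n^2$.
\end{lemma}

\begin{proof}
Put $c_k=1/y_k-1>0$ and $\xi_k=c_k(v_k+v_{k-1})$. From \eqref{eq:toda} we get $\dot c_k=c_k(v_k-v_{k-1})/y_k$, and then
\[
\frac{\dot P_k}{t^2y_ky_{k+1}}=2+\xi_k-\xi_{k+1},\qquad\dot\xi_k=\frac{c_k}{y_k}(P_k-P_{k-1}).
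\]
Eliminating $\xi$ leads to
\begin{equation}\label{eq:elliptic}
t\,\partial_t\Big(\frac{\dot P_k}{t^2y_ky_{k+1}}\Big)+\frac{c_{k+1}}{y_{k+1}}(P_{k+1}-P_k)+\frac{c_k}{y_k}(P_{k-1}-P_k)=0 .
\end{equation}

By Lemma~\ref{lem:asymp}, $P_k\to n^2$ as $t^2+k^2\to\infty$. For fixed $k$ and $t\to0$, the series \eqref{eq:Dlambda} gives
\[
P_k\to\big(\ell(\lambda+k+1)-\ell(\lambda+k)\big)^2\le n^2,
\]
with equality for all $k$ if $\lambda=0$. So if $\sup P>n^2$, the supremum is attained on a compact subset of $\Z\times(0,\infty)$. Choose a point of this set with $k$ maximal. There $\dot P_k=0$ and $\ddot P_k\le0$. The first and third terms in \eqref{eq:elliptic} are then non-positive, and the second is negative. This is a contradiction. For $\lambda=0$ the same argument applies to $-P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $w=-\log(1-y_0)$, and let $W=-2\log a_n$ be the same function for $\lambda=0$. We have to show that $w\le W$. By \eqref{eq:toda},
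\[
\dot w=v_{-1}-v_0,\qquad\ddot w=t^2(2y_0-y_1-y_{-1}).
\]
Lemma~\ref{lem:P} gives
\[
t^2y_0(y_1+y_{-1})\le2n^2-v_0^2-v_{-1}^2\le2n^2-\tfrac12\dot w^2 .
\]
Hence $2n^2-\frac12\dot w^2>0$ and
\begin{equation}\label{eq:ode}
\ddot w\ge2t^2(1-e^{-w})-\frac{2n^2-\frac12\dot w^2}{1-e^{-w}} .
\end{equation}
For $\lambda=0$ we have $P_k=n^2$ and $v_{-1}=-v_0$, so that $W$ satisfies \eqref{eq:ode} with equality.

Now let $\lambda\ne0$. Both $w$ and $W$ tend to $0$ as $t\to\infty$. As $t\to0$, \eqref{eq:Dlambda} gives
\[
w=-2\,\#\{i:\lambda_i=0\}\log t+O(1),
\]
and so $w-W\to-\infty$. If $w-W$ were positive somewhere, it would have a positive maximum. At that point $\dot w=\dot W$ and $\ddot w\le\ddot W$. But for this fixed value of $\dot w$ the right-hand side of \eqref{eq:ode} is strictly increasing in $w$, which forces $\ddot w>\ddot W$.
\end{proof}

\subsection{The limit of $a_n$}\label{subsec:limit}

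For completeness we derive \eqref{eq:limit}. Take $\lambda=0$ and write $y=y_0=1-a_n^2$ and $v=v_0=\dot a_n/a_n$. By Lemmas~\ref{lem:monotone} and~\ref{lem:P} and by \eqref{eq:toda}, $y$ is non-increasing in $t$, $0\le v\le n$, and
\[
\dot v=\frac{n^2-v^2-t^2y^2}y .
\]
Fix a small $\epsilon>0$. Suppose that $y(\tau n)\ge(1+2\epsilon)/\tau$. Then $ty\ge(1+\epsilon)n$ on an interval $[\tau'n,\tau n]$, with $\tau'<\tau$ independent of $n$. On this interval $\dot v\le-\epsilon n^2$, which contradicts $0\le v\le n$ for large $n$.

Suppose next that $y(\tau n)\le(1-2\epsilon)\min(1,1/\tau)$. Then $ty\le(1-\epsilon)n$ on an interval $[\tau n,\tau''n]$, and there $\dot v\ge\epsilon n^2/2$ whenever $v^2\le\epsilon n^2/2$. So $v\geq n\sqrt{\epsilon/2}$ on most of the interval, and $\log a_n$ increases by an amount of order $n$. For large $n$ this contradicts $2\epsilon\le a_n^2\le1$. We conclude that $y(\tau n)\to\min(1,1/\tau)$, which is \eqref{eq:limit}.

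\end{document}
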